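\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,indentfirst}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{Prop}{Proposition}
\theoremstyle{remark}
\newtheorem{oss}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Uni}{Uni}

\begin{document}

\title{\textbf{The uniqueness of tangent flows of zero-Maslov Lagrangians in Calabi-Yau 3-folds}}
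\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}. The \textit{tangent flows} of a \textit{zero-Maslov Lagrangian mean curvature flow} in a Calabi-Yau 3-fold are sums of cones over \textit{Special Legendrian integral cycles}. We prove that the tangent flow at every point of the first singular time is unique, whatever the singularities, multiplicities and phases of these cones. The same holds for blow-downs of ancient solutions in $\C^3$.

\section{Introduction}

\textit{Special Lagrangian} 3-folds are central to the picture of \textit{Mirror Symmetry} proposed in \cite{SYZ}, but they are hard to construct. R.P. Thomas and S.-T. Yau \cite{TY} suggested obtaining them as limits of the \textit{mean curvature flow} of Lagrangians with vanishing Maslov class. A. Neves \cite{N2} showed that this flow does become singular in finite time, and D. Joyce \cite{J} has described a programme in which the flow is continued by surgery. Such a programme requires an understanding of the singularities.

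The basic result is again due to Neves \cite{N1}: every sequence of parabolic rescalings about a singular point has a subsequence converging to a finite sum of Special Lagrangian cones. In complex dimension three, C. Bellettini and T. Rivi\`ere \cite{BR} proved that each of these cones is smooth outside finitely many rays.

Do the cones depend on the sequence of rescalings, or does every singularity have a well-defined shape?

We answer this question for Calabi-Yau 3-folds.

\medskip

\textbf{Setting and results}. A Calabi-Yau 3-fold $(X,g,J,\Omega)$ is a K\"ahler manifold with a parallel form $\Omega$ such that each tangent space is isomorphic to $\C^3$ with $\Omega=dz^1\wedge dz^2\wedge dz^3$. An oriented immersed Lagrangian $L$ is \textit{zero-Maslov} if $\Omega|_L=e^{i\theta}\vol_L$ for a real function $\theta$, the \textit{Lagrangian angle}. Its mean curvature is $H=J\nabla\theta$, and along the flow $\theta$ solves the heat equation. A \textit{Special Lagrangian cone of phase $\theta_0$} is a dilation-invariant locally integral cycle in $\C^3$ calibrated by $\re(e^{-i\theta_0}\Omega)$, see \cite{HL}. For currents we refer to \cite{F}.

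\begin{thm}\label{thm:main}
Let $(L_t)_{0\le t<T}$, $T<\infty$, be a smooth mean curvature flow of closed immersed zero-Maslov Lagrangians in a compact Calabi-Yau $3$-fold or in $\C^3$, and let $x_0$ be any point. There are Special Lagrangian cones $C_1,\dots,C_N$, possibly of different phases, such that in normal coordinates at $x_0$
\[(T-t)^{-1/2}L_t\longrightarrow C_1+\dots+C_N\qquad\text{as }t\uparrow T\]
as currents, and the volume measures converge to $\|C_1\|+\dots+\|C_N\|$. In particular the tangent flow at $(x_0,T)$ is unique.
\end{thm}

\begin{oss}
Nothing is assumed about the cones. The Lagrangians need not be exact, rational or almost calibrated.
\end{oss}

The currents $L_t$ converge as $t\uparrow T$ to an integral cycle $L_T$, from which the flow would have to be restarted.

\begin{cor}\label{cor:final}
The cycle $L_T$ has a unique tangent cone at every point, namely $C_1+\dots+C_N$.
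\end{cor}

Finer rescalings of a singularity produce ancient solutions. These also have a well-defined asymptotic shape.

\begin{thm}\label{thm:ancient}
Let $(L_t)_{t<0}$ be a smooth, properly immersed, zero-Maslov Lagrangian mean curvature flow in $\C^3$ with uniformly bounded angle and area ratios. Then $|t|^{-1/2}L_t$ converges as $t\to-\infty$, in the sense of theorem \ref{thm:main}, to a sum of Special Lagrangian cones.
\end{thm}

It was known that the set of phases does not depend on the sequence (\cite{N1}, and \cite{LLS} for ancient solutions). Lotay, Schulze and Sz\'ekelyhidi \cite{LSS} proved uniqueness for rational flows of surfaces when one tangent flow is a pair of transverse planes. Li and Sz\'ekelyhidi \cite{LS} treated exact flows in $\C^2$ with a tangent flow of multiplicity one, and exact flows in $\C^n$ with an integrable tangent cone of multiplicity one whose link is smooth and connected. Chang, Qiu and Zhang \cite{CQZ} treat two transverse planes with different angles. For time-independent Special Lagrangians, the results that go beyond Simon's theorem \cite{Si} assume multiplicity one and integrability: see Collins and Li \cite{CL} for cylinders, and Li \cite{Li} for certain links with transverse double points.

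\medskip

Our main tool is a \L ojasiewicz inequality near an arbitrary Special Legendrian cycle. Let $\omega=\iota_x\re\Omega$ be the \textit{Special Legendrian semi-calibration} of $S^5\subset\C^3$. For a Lipschitz map $u$ from a closed Riemann surface $S$, possibly disconnected, to $S^5$, set
\[\nu^2=\tfrac12|\nabla u|^2-*u^*\omega,\qquad E(u)=\frac12\int|\nabla u|^2,\qquad \cA(u)=\int u^*\omega,\qquad\cD(u)=\int\nu^2 .\]
Thus $E=\cA+\cD$. The \textit{defect} $\nu\ge0$ vanishes exactly where $u$ is weakly conformal and Special Legendrian. We call $(S,u,m)$ \textit{$(\Lambda,\ep)$-admissible} if $m:S\to[\ep,\ep^{3/4}]$ is Lipschitz and
\begin{equation}\label{eq:adm}
\int_S\frac{\nu^2+|\nabla m|^2}{m^2}\le\Lambda,\qquad\int_S m\,|\nabla u|^2\le\Lambda\ep .
\end{equation}
For $m\equiv\ep$ this says that the area is bounded and $\|\nu\|_{L^2}=O(\ep)$. A variable $m$ allows a larger defect on sets of small area, and the flow requires this. With $\log_j$ the $j$-fold logarithm, put for small $\sigma$
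\[\Psi_n(\sigma)=\sigma\,\log_1\tfrac1\sigma\cdots\log_{n-1}\tfrac1\sigma\,\big(\log_n\tfrac1\sigma\big)^2,\qquad\Psi_n(0)=0 .\]
Near $0$ these functions are increasing and subadditive, $\Psi_{n+1}=o(\Psi_n)$, and $1/\Psi_n$ is the derivative of $1/\log_n\frac1\sigma$.

\begin{thm}\label{thm:loj}
For all $\Lambda$ and $A$ there are $n\ge1$ and $\ep_0>0$ such that every $(\Lambda,\ep)$-admissible triple with $\ep<\ep_0$ and $|\cA(u)-A|<\ep_0$ satisfies
\[\Psi_n(|\cA(u)-A|)\le\ep .\]
The constants do not depend on the topology of $S$.
\end{thm}

\textbf{The proof}. As in \cite{BR}, we start from the positivity of intersections of Special Legendrian planes and from the study of pairs of sheets. We use positivity in integral form, through an angular form on $S\times S$. For exact pseudoholomorphic curves this is how Zhang \cite{Z} bounds the genus by the area. Our surfaces satisfy no equation and have arbitrary genus. In section \ref{sec:prelim} we bound instead their total curvature at resolution $m$.

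The proof of theorem \ref{thm:loj} then has two parts. In the first (section \ref{sec:genus}) we merge the sheets that are much closer than $m$, in the spirit of Almgren's retractions \cite{Alm}, and reconnect them into a surface of bounded genus. In the second (section \ref{sec:bounded}) we perform Simon's finite dimensional reduction \cite{Si} near a nodal surface. The reduced energy is analytic in variables that include $t\log|t|$ and $1/\log|t|$, where $t$ is a gluing parameter. We prove this in section \ref{sec:loop} with the loop group method of Dorfmeister, Pedit and Wu \cite{DPW}, which Traizet \cite{Tr} has used to open nodes. An o-minimal argument due to Kurdyka \cite{K} concludes.

In section \ref{sec:flow} we slice the rescaled Lagrangian by a sphere and multiply by $e^{-i\theta/3}$. This turns all the phases into a single one. The result is admissible, with $m$ measuring the distance of $\theta$ from a finite set, and we obtain a \L ojasiewicz inequality for the Gaussian area.

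\medskip

We write $a\ls b$ for $a\le Cb$, with $C$ independent of $\ep$ and of the particular surface or term of a sequence. The constants $C$ and $c>0$ may change from line to line, and $\ep$ is small unless otherwise stated.

\section{Preliminaries: the defect and a two-point positivity estimate}\label{sec:prelim}

\textbf{The defect}. For $x\in S^5$ define $J_x$ on $\C^3=\R^6$ by $\omega_x(a,b)=\la J_xa,b\ra$. It vanishes on $\C x$ and is an orthogonal complex structure on $(\C x)^\perp$, whose complex lines are the Special Legendrian planes. For $a\in(\C x)^\perp$ we have $\re\Omega(W,a,J_xa)=|a|^2\la W,x\ra$. By $SU(3)$-invariance it suffices to check these facts at $x=(1,0,0)$. In an oriented orthonormal frame of $S$ they give
\begin{equation}\label{eq:defect}
\nu^2=\tfrac12|u_2-J_uu_1|^2+\tfrac12\la iu,u_1\ra^2,\qquad|\re\Omega(W,u_1,u_2)|\ls\nu|\nabla u||W|\ \text{ if }W\perp u.
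\end{equation}
Vary $u$ in $S^5$ with velocity $W$, and the metric of $S$ with velocity $\dot g$. Differentiating $E=\cA+\cD$ and using $d\omega=3\re\Omega$, we get from (\ref{eq:defect})
\begin{equation}\label{eq:force}
|\dot E|\ls\int\nu\,\big(|\nabla W|+(|W|+|\dot g|)|\nabla u|\big).
\end{equation}
There is also $\sigma_0>0$ such that for every compact subsurface $U$
\begin{equation}\label{eq:iso}
E(u|_U)\le\sigma_0\quad\Longrightarrow\quad E(u|_U)\ls\cD(u|_U)+l^2,\qquad l=\text{length}(u|_{\p U}).
\end{equation}
Indeed, after coning off the boundary loops, the isoperimetric inequality in $\R^6$ gives $|\cA(u|_U)|\ls l^2+(E+l^2)^{3/2}$.

\medskip

\textbf{The surface $(u,m)$}. Fix an admissible triple. By approximation we may assume that $F=(u,m):S\to S^5\times(0,\infty)\subset\R^7$ is a smooth immersion. Here and in section \ref{sec:genus}, $S$ carries the metric induced by $F$. Let $\vec S$ be the oriented tangent plane and put $\mu^2=1-\omega(\vec S)$. The plane $\vec S$ is within $C\mu$ of a Special Legendrian plane at $u$. Since area is bounded by energy, (\ref{eq:adm}) gives
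\begin{equation}\label{eq:geom}
\int\frac{\mu^2}{m^2}\ls1,\qquad\int m\ls\ep,\qquad\text{area}(S)\ls1,\qquad|\nabla m|\ls\mu\ls1 .
\end{equation}
Inequality (\ref{eq:iso}) also holds with the area and $\int\mu^2$ in place of $E$ and $\cD$. The next lemma replaces the monotonicity formula.

\begin{lem}\label{lem:mono}
For $a\in S^5$, $s>0$ and $\rho^2=|u-a|^2+m^2+s^2$,
\[\int_S\frac{|(u-a)^\perp|^2+m^2+s^2}{\rho^4}\ls1 .\]
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:mono}]
Stokes' theorem for the 1-form $\omega_u(Y,du)$ gives $|\int\dv_SY|\ls\int(\mu|\nabla Y|+|Y|)$ for all $Y:S\to\R^7$. Put $Z=F-(a,0)$. The field $Y=Z/\rho$ has divergence at least $1/\rho$, so $\int\rho^{-1}\ls1+\int\mu/m\ls1$. The field $Y=Z/\rho^2$ has divergence $2(|Z^\perp|^2+s^2)/\rho^4$. Moreover $m+|(u-a)^\perp|\ls|Z^\perp|+\mu\rho$. Hence the integral $I$ of the statement satisfies
\[I\ls1+\int\frac{\mu}{\rho^2}\le1+\Big(\int\frac{\mu^2}{m^2}\Big)^{1/2}I^{1/2}.\qedhere\]
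\end{proof}

\textbf{Positivity for pairs of points}. On $S\times S$ put
\[d=u(p)-u(q),\qquad w^2=m(p)^2+m(q)^2,\qquad\rho^2=|d|^2+w^2 .\]

\begin{lem}\label{lem:two}
$\displaystyle\iint\frac{w^2}{\rho^6}\,|\vec S_p-\vec S_q|^2\ls1$.
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:two}]
Let $I=I(p)$ be the orthogonal complex structure on $\R^6\oplus\C$ that equals $J_{u(p)}$ on $(\C u(p))^\perp$ and $i$ on $\C u(p)\oplus\C$. Set $Z=(d,w)$, $\zeta=Z/\rho$ and $\alpha=\la I\zeta,d\zeta\ra$. Let $\Pi$ be the projection orthogonal to $\zeta$ and $I\zeta$. The matrices $dI$ and $I\,dI$ are skew, so $(dI)\zeta$ is orthogonal to $\zeta$ and $I\zeta$. Therefore
\[\rho^2d\alpha=\la I\Pi dZ\wedge\Pi dZ\ra+\la\rho(dI)\zeta\wedge\Pi dZ\ra .\]
Put $r=\mu(p)+\mu(q)+\rho$. Choose $I$-linear isometries $L_p:T_pS\to\R^6$ and $L_q:T_qS\to\R^6$ within $Cr$ of $du_p$ and $du_q$. Then $\Pi dZ=K+O(r)$, where $K(a,b)=\Pi(L_pa-L_qb)$ is complex linear. Let $k_1\ge k_2$ be its singular values. The square of $\la IK\wedge K\ra$ is $8k_1^2k_2^2$ times the volume form. All other terms of $\rho^4(d\alpha)^2$ are $O(k_1^2k_2r+k_1^2r^2+k_1r^3+r^4)$. Since $\iint(d\alpha)^2=0$, Young's inequality gives
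\begin{equation}\label{eq:MA}
\iint\frac{k_1^2k_2^2}{\rho^4}\ls\iint\frac{k_1^2r^2+r^4}{\rho^4}.
\end{equation}
For a unit vector $a$, the number $|\Pi L_pa|$ is the distance of $\zeta$ from the image of $L_p$, and similarly at $q$. So $k_1\rho\ls|d^{\perp_p}|+|d^{\perp_q}|+w+r\rho$, and
\[k_1^2r^2+r^4\ls\mu(p)^2+\mu(q)^2+|d^{\perp_p}|^2+|d^{\perp_q}|^2+w^2+\rho^4 .\]
Apply lemma \ref{lem:mono} in the variable $q$ with $a=u(p)$ and $s=m(p)$, and symmetrically. In particular $\int\rho^{-4}dq\ls m(p)^{-2}$. By (\ref{eq:geom}), the right side of (\ref{eq:MA}) is bounded, and so is $\iint w^2r^2\rho^{-6}$. Finally, for unit $a,b$ and with complex wedge products,
\[k_1k_2=|L_pa\wedge L_qb\wedge\zeta|\ge\frac w\rho\,|L_pa\wedge L_qb|\ge\frac w\rho\big(c\,|\vec S_p-\vec S_q|-Cr\big).\qedhere\]
\end{proof}

\section{Tools from loop groups}\label{sec:loop}

For $t=e^{-\ell+i\vartheta}$ let $N_t=\{zw=t,\ |z|,|w|\le1\}$, a cylinder of length $\ell$, and set
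\[\mathbf t(t)=(1/\ell,\ t,\ t\ell)\in\R\times\C\times\C .\]
Let $N_0$ be the \textit{disjoint} union of the two unit discs, and put $\mathbf t(0)=0$.

\begin{lem}\label{lem:neck}
Let $p\in S^5$ and $\sigma>0$. There are a neighbourhood $\mathcal U$ of $(p,p,0)$ in $H^{5/2}(S^1,S^5)^2\times\R^5$ and real analytic maps $\mathcal N:\mathcal U\to H^{3/2}(S^1,\R^6)^2$ and $\mathcal H:\mathcal U\to\R$ with the following property. If $(a_+,a_-,\mathbf t(t))\in\mathcal U$, there is a harmonic map $h:N_t\to S^5$ with $|h-p|\le\sigma$ and boundary values $a_\pm$, whose normal derivatives and energy are the values of $\mathcal N$ and $\mathcal H$ at this point.
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:neck}]
Write $\mathfrak{so}(6)=\mathfrak k\oplus\mathfrak p$, with $\mathfrak k$ the stabilizer of $p$. Let $\mathcal L$ be the Banach Lie algebra of absolutely convergent series $\sum_j\xi_j\lambda^j$, $|\lambda|=1$, with $\xi_j\in\mathfrak k^\C$ for even $j$ and $\xi_j\in\mathfrak p^\C$ for odd $j$. Then $\mathcal L=\mathcal L_u\oplus\mathcal L_+$, where $\mathcal L_u$ consists of the real loops, and $\mathcal L_+$ of the loops with $\xi_j=0$ for $j<0$ and $\xi_0\in i\mathfrak k$. By the inverse function theorem, every $\Phi\in\exp\mathcal L$ near the identity factors as $\Phi=\Uni(\Phi)B$ with $\Uni(\Phi)\in\exp\mathcal L_u$ and $B\in\exp\mathcal L_+$. The map $\Uni$ is real analytic, also for loops with coefficients in the algebras $H^{3/2}(S^1)$ and $H^{5/2}(S^1)$. We use the following result of \cite{DPW}: \textit{if $\Phi$ is holomorphic in $\zeta$ and $\Phi^{-1}\p_\zeta\Phi$ contains no power $\lambda^j$ with $j\le-2$, then $\Uni(\Phi)|_{\lambda=1}\,p$ is a harmonic map to $S^5$.}

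Let $\mathcal B^k$ be the space of sums $f_0+f_+(z)+f_-(w)$, where $f_\pm$ are holomorphic in the unit disc, vanish at $0$ and have boundary values in $H^k$. For $k=\frac32,\frac52$ the rule $zw=t$ defines a product on $\mathcal B^k$ which is analytic in $t$, also at $t=0$. Write $z=e^{-\zeta}$, $\zeta=s+i\phi$, and $'=\p_\zeta=w\p_w-z\p_z$.

Take small data $\beta\in\mathfrak p$ and $P(z),Q(w)\in\mathcal B^{3/2}\otimes\mathfrak p^\C$ with $P(0)=Q(0)=0$. We look for $A\in\mathcal L_u$ with $A|_{\lambda=1}=0$, and for $U=\exp Y$, where $Y$ is a loop with coefficients in $\mathcal B^{5/2}$ and no constant term in $(z,w)$, such that
\[U^{-1}U'-iU^{-1}AU=\lambda^{-1}(P+Q)+\alpha,\qquad\im A_{-1}=\beta .\]
Here $\alpha$ may be any loop independent of $(z,w)$ with $\alpha_j=0$ for $j\le-2$. At zero the linearized equations prescribe $Y'$, $(A_j)_{j\le-2}$ and $\im A_{-1}$. These determine $(Y,A)$ isomorphically, because the condition at $\lambda=1$ fixes $A_0$ and $\re A_{-1}$. So there is a solution, real analytic in $(\beta,P,Q,t)$.

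At $t=0$ taking the constant term is multiplicative, so $-iA=\alpha$, which forces $A=i(\lambda^{-1}-\lambda)\beta$. Hence
\[A=i(\lambda^{-1}-\lambda)\beta+(\re t)A^{(1)}+(\im t)A^{(2)}\]
with $A^{(1)},A^{(2)}$ analytic. Put $\beta=b/\ell$. Then both $A$ and $\ell A$ are analytic functions of $(b,P,Q,\mathbf t)$.

Apply the quoted result to $\Phi=e^{-i\zeta A}U=e^{\phi A}e^{-isA}U$. The factor $e^{\phi A}$ is real and equals the identity at $\lambda=1$. So for $q\in\mathfrak p$
\[h=e^q\,\Uni(e^{-isA}U)|_{\lambda=1}\,p,\qquad0\le s\le\ell,\]
is a single-valued harmonic map on $N_t$, uniformly close to $p$. Its values and normal derivatives at $s=0$ and $s=\ell$ are analytic in $(q,b,P,Q,\mathbf t)$. At $\mathbf t=0$ they are those of the two harmonic discs obtained in the same way from $U(z,0)$ and $e^{(\lambda^{-1}-\lambda)b}U(0,w)$.

At the origin, the differential of the boundary values in $(q,b,P,Q)$ is
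\[\big((q+2\re\hat P)p,\ (q+2b+2\re\hat Q)p\big),\qquad\hat P'=P,\quad\hat Q'=Q .\]
This is an isomorphism, so $(a_+,a_-)$ can be used as coordinates in place of $(q,b,P,Q)$. Finally, scale $(q,b,P,Q)$ to zero with $\mathbf t$ fixed. Along this path the derivative of the energy is a boundary integral of analytic quantities, and the path ends at a constant map. So the energy is analytic as well.
\end{proof}

\section{First part of the proof of theorem \ref{thm:loj}: \newline reduction to bounded genus}\label{sec:genus}

\begin{Prop}\label{prop:genus}
For every $\Lambda$ there is $\Lambda'$ with the following property. For small $\ep$ and every $(\Lambda,\ep)$-admissible $(S,u,m)$ there is a $(\Lambda',\ep)$-admissible $(\Sigma,u',m')$ such that $\Sigma$ has at most $\Lambda'$ components, each of genus at most $\Lambda'$, and $|\cA(u')-\cA(u)|\le\Lambda'\ep^{9/8}$.
\end{Prop}

The proof takes up this section.

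\medskip

\textbf{A covering}. For $z=(x,m)\in\R^6\times(0,\infty)$ put $r(z)=10^{-4}m$. Given points $z_i$, write $r_i=r(z_i)$ and let $B_i(k)$ be the ball of centre $z_i$ and radius $kr_i$. Choose a maximal family $z_i\in F(S)$ with the balls $B_i(1/3)$ disjoint. The balls $B_i(1)$ cover $F(S)$, and the balls $B_i(1000)$ have bounded overlap. By lemma \ref{lem:mono} the sets $S_i(k)=F^{-1}B_i(k)$, $k\le1000$, have area $\ls r_i^2$.

For each $i$ choose a point of $S_i(500)$ and a Special Legendrian plane $P_i\subset\R^6$ at its image so as to minimize, up to a factor $2$,
\[\delta_i=r_i^{-2}\int_{S_i(500)}|\vec S-P_i| .\]
Let $s_i$ be the sum of the $\delta_j$ for which $B_j(500)$ meets $B_i(500)$. We claim that
\begin{equation}\label{eq:sums}
\sum s_i^2\ls1,\qquad\sum s_ir_i^2\ls\ep^{3/4}.
\end{equation}
It suffices to prove this for $\delta_i$. Averaging over the chosen point gives
\[\delta_i^2\ls r_i^{-4}\iint_{S_i(500)^2}|\vec S_p-\vec S_q|^2+r_i^{-2}\int_{S_i(500)}\mu^2,\]
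so the first bound follows from lemma \ref{lem:two} and (\ref{eq:geom}). For the second, the area $a(\varrho)$ of $S_i(\varrho/r_i)$ satisfies $a\ls\int_{S_i(1000)}\mu^2+(a')^2$ by (\ref{eq:iso}). Hence either $a(500r_i)\ls\int_{S_i(1000)}\mu^2$, or $a(1000r_i)\ge cr_i^2$. Indices of the first kind contribute $\ls\int\mu^2\ls\ep^{3/2}$ to $\sum\delta_ir_i^2$. For the others $\sum r_i^2\ls1$, so $\sum r_i^4\ls\ep^{3/2}$, and Cauchy-Schwarz concludes.

\begin{lem}\label{lem:planes}
There is $N=N(\Lambda)$ such that the following holds for all small $s_0>0$.
\begin{description}
\item[(i)] If $\delta_i\le s_0$, there is a family $Z_i$ of at most $N$ affine planes parallel to $P_i$, with repetitions allowed, such that $F_*S-\sum_{p\in Z_i}[p]=\p R_i$ in $B_i(300)$, with $R_i$ integral and $\mathbf M(R_i)\ls\delta_ir_i^3$.
\item[(ii)] Each point of these planes in $B_i(150)$ is within $r_i/100$ of $F(S)$. If there is such a point, $S_i(160)$ has area at least $cr_i^2$.
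\item[(iii)] If $s_i\le s_0$ and $z_j\in B_i(100)$, there is a \emph{matching} between $Z_i$ and $Z_j$: a bijection between subfamilies containing all planes that meet $B_i(120)$, which moves each plane by $\ls s_ir_i$ within $B_i(150)$.
\end{description}
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:planes}]
Rescale so that $r_i=1$ and $z_i=0$. Use coordinates $(y,y')\in P_i\times P_i^\perp$ and restrict $F_*S$ to the cylinder $\{|y|,|y'|<300\}$. For a regular value $y_0$ of $y$, apply the homotopy $(y,y')\mapsto(y_0+t(y-y_0),y')$, $1\le t<\infty$. The boundary never enters the open cylinder. The limit is the sum of the planes through the points above $y_0$, counted with signs. The mass swept inside the cylinder is at most
\[C\int_{S_i(500)}\int_1^{C/|y-y_0|}|y-y_0|\,t\,|\vec S-P_i|\,dt\ls\int_{S_i(500)}\frac{|\vec S-P_i|}{|y-y_0|},\]
whose mean over $y_0$ is $\ls\delta_i$. The mean number of points above $y_0$ is bounded, and a negative sign occurs only on a set of measure $\ls\delta_i$. A suitable $y_0$ gives (i). Testing (i) on a bump function times the area form of $P_i$ gives (ii).

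In (iii) we may assume that a plane of one family meets $B_i(125)$. The same test gives a lower area bound nearby, so $|P_i-P_j|\ls s_i$. Slice $R_i-R_j$ by a suitable fibre $\{y=y_0\}$ with $|y_0|<1$. We get an integral 1-current of mass $\ls s_i$ whose boundary in $B_i(150)$ is the difference of the two sets of intersection points. Its decomposition into paths gives the matching.
\end{proof}

Put $Z_i=\emptyset$ if $\delta_i>s_0$. Below we fix a small $\eta>0$ depending on $\Lambda$, and then $s_0$ depending on $\eta$.

\medskip

\textbf{A coherent labelling of the planes}. The matchings need not compose correctly: this reflects the branch points of $S$, whose number is not bounded. We now replace them by maps that do.

The function $r$ is constant on each plane. For $p,p'\in Z_i$ let $n(p,p')$ be the perpendicular vector from $p$ to $p'$, and put $d(p,p')=|n(p,p')|/(r(p)+r(p'))$. The \textit{$t$-clusters} are the classes of the equivalence relation generated by $d<t$. They have diameter $\ls Ntr_i$, so for small $t$ the constructions below are local.

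Pick $t\in[\eta,2\eta]$ and a unit vector $e\in\R^7$, uniformly and independently. Call $i$ \textit{good} if $s_i\le s_0$ and the planes of $Z_i$ meeting $B_i(100)$ satisfy at least one of the following, with $C_0$ a large constant:
\begin{description}
\item[(a)] no pair has $|d(p,p')-t|\le C_0s_i$;
\item[(b)] no pair with $d(p,p')\ge\eta/2$ has $|\la n(p,p'),e\ra|\le C_0s_ir_i$.
\end{description}
Each condition fails with probability $\ls s_i$, and the two are independent. By (\ref{eq:sums}) we can fix $t$ and $e$ so that \textit{the number of bad indices is bounded}.

Order each $Z_i$ by putting $p<p'$ when $\la n(p,p'),e\ra>0$, and break ties arbitrarily. Let $j,k$ be good, with $z_k\in B_j(50)$. Identify $Z_j$ and $Z_k$ by a matching, and consider the equivalence relation generated by the $t$-clusters of both. On each class let $\beta_{jk}:Z_j\to Z_k$ be the bijection that carries the order of $Z_j$ to the order of $Z_k$. We use it for planes meeting $B_j(60)$. Two matchings differ by a permutation that preserves each $t$-cluster, so $\beta_{jk}$ does not depend on the matching, and $\beta_{kj}=\beta_{jk}^{-1}$. It moves planes by $O(\eta r_j)$. Here and below the constants in $O(\eta)$ do not depend on $\eta$.

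\begin{lem}\label{lem:cocycle}
If $j,k,l$ are good and $z_k,z_l\in B_j(22)$, then $\beta_{kl}\beta_{jk}=\beta_{jl}$ on the planes meeting $B_j(30)$.
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:cocycle}]
Identify the three families with $Z_j$ by matchings. If (a) holds for $j$, the three partitions into $t$-clusters coincide. All three maps then preserve the order on each cluster, and the claim follows.

Suppose that (b) holds. Call \textit{fine} the $\eta/2$-clusters of $Z_j$. They refine all three partitions, and the three orders agree on pairs from different fine clusters. Let $K$ be a class of the relation generated by the three partitions. Split $K$ into maximal runs of consecutive planes lying in one fine cluster. The runs, and the order in which they occur, are the same for the three orders. Each class used to define $\beta_{jk}$ is a union of runs. So $\beta_{jk}$ maps each run to itself, and it therefore carries the order of $Z_j$ to that of $Z_k$ on the whole of $K$. The same is true of the other two maps, and the claim follows.
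\end{proof}

\textbf{Gluing the planes}. We assemble the planes into a surface by a standard construction going back to Whitney (compare \cite{FIKLN}). A \textit{sheet} is a pair $a=(j,p)$ with $j$ good and $p\in Z_j$ meeting $B_j(3)$. Sheets $(j,p)$ and $(k,p')$ are \textit{adjacent} if $B_j(10)$ meets $B_k(10)$ and $\beta_{jk}p=p'$. Let $\chi_k$ be a standard bump function, equal to $1$ on $B_k(3/2)$ and supported in $B_k(2)$. Define
\[G_a:p\cap B_j(8)\to\bigoplus_{\text{sheets }b}\R^8\]
as follows. The component $b=(k,p')$ of $G_a(y)$ is $\chi_k(y)\,(1,(y-z_k)/r_k)$ if $b$ is adjacent to $a$, and zero otherwise. Only boundedly many components are non-zero.

By lemma \ref{lem:cocycle}, the maps of two adjacent sheets are $O(\eta)$-close on their common domain, with any fixed number of scaled derivatives, once the two planes are identified by projection. Conversely, let $y$ lie outside the balls $B_i(30)$, $i$ bad. By lemma \ref{lem:planes} (ii), $y\in B_l(5/4)$ for some good $l$. So one component of $G_a$ equals $(1,(y-z_l)/r_l)$ near $y$. If $|G_a(y)-G_b(y')|<1/2$, this component of $G_b(y')$ is non-zero. Then $a$ and $b$ are adjacent by lemma \ref{lem:cocycle}, and $|y-y'|\ls r_j|G_a(y)-G_b(y')|$.

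Thus, away from the bad balls, the images are uniformly embedded discs, and in each ball of a small fixed radius they are $O(\eta)$-close to one another. Let $\Pi_a$ be the nearest point projection onto the image of $G_a$, and $\mathbf n_a$ the orthogonal projection onto the normal space at that point. Take a partition of unity $\psi_a$ with bounded derivatives, supported where the first entry of the component $a$ exceeds $1/4$. Let $\mathbf n$ be the spectral projection of $\sum\psi_a\mathbf n_a$ for the eigenvalues near $1$. Locally the equation
\[\mathbf n(w)\Big(w-\sum\psi_a(w)\Pi_a(w)\Big)=0\]
is an $O(\eta)$ perturbation of the equation of a single disc. By the implicit function theorem it defines an oriented surface $S''$. Put $F''=\sum\psi_aG_a^{-1}\Pi_a:S''\to\R^7$. Outside the balls $B_i(40)$, $i$ bad, this is a proper immersion with the following property:

\smallskip
\noindent$(*)$ \textit{over $B_j(5)$, $j$ good, $S''$ consists of exactly one graph over each plane of $Z_j$ passing there, of $C^2$ norm $O(\eta)$ at scale $r_j$.}

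\medskip

\textbf{Collapsing nearby sheets}. The slope $O(\eta)$ must be improved to $O(s_j)$. Put $\eta'=\sqrt\eta$. For $p\in Z_j$ take the barycentre of the $t'$-cluster of $p$ and average it over $t'\in[\eta',2\eta']$. This gives a plane $\bar p$ parallel to $P_j$. It depends in a Lipschitz way on the family $Z_j$, and $\bar p=\bar p'$ when $d(p,p')<\eta'$. Let $b_p$ be a fixed smooth function of $\dist(y,p)/(\eta'r(p))$, equal to $1$ on $[0,\frac1{10}]$ and to $0$ on $[\frac15,\infty)$. On $B_j(50)$ define
\[\Phi_j(y)=y+\Big(1-\prod_{p'\in Z_j}(1-b_{p'}(y))\Big)\big(\pi_{\bar p}(y)-y\big),\]
where $\pi_{\bar p}$ is the orthogonal projection and $p$ is any plane with $b_p(y)\neq0$. The choice of $p$ does not matter. This smooth map commutes with translations along $P_j$, moves points by less than $r_j/100$, and equals $\pi_{\bar p}$ on $p$ and on the graph over $p$ in $(*)$.

Let $\varphi_j$ be a partition of unity on $\bigcup B_j(3/2)$, subordinate to the $B_j(2)$ and with bounded scaled derivatives. Put $\Phi=\mathrm{id}+\sum\varphi_j(\Phi_j-\mathrm{id})$. Parts (ii) and (iii) of lemma \ref{lem:planes} give
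\begin{equation}\label{eq:Phi}
|\nabla^k(\Phi-\Phi_i)|\ls s_ir_i^{1-k}\quad\text{on }B_i(10),\qquad k=0,1,2 .
\end{equation}
For $s_i>s_0$ this is trivial. So over $B_i(5)$, $i$ good, the map $F'=\Phi\circ F''$ is an immersion whose tangent plane is within $Cs_i$ of $P_i$ and whose second fundamental form satisfies $|\mathrm{II}|\ls s_i/r_i$. By (\ref{eq:sums}), $\int|\mathrm{II}|^2\ls1$.

\begin{proof}[\bf proof of proposition \ref{prop:genus}]
\textsl{Step 1: the surface.} Take a cut-off function equal to $1$ on the bad balls $B_i(50)$ and supported in the bad balls $B_i(60)$, and pull it back by $F''$. By the coarea formula one of its regular levels has bounded total curvature, and bounded length in units of $r$. So it has boundedly many components. Let $\Sigma'$ be the corresponding sublevel set, with the metric induced by $F'$. Cap each boundary curve by a cone, parametrized with bounded Lipschitz constant on a disc of the same boundary length. This gives a closed Riemann surface $\Sigma$ and a map $F'=(x',m'):\Sigma\to\R^7$. A closed component of $\Sigma'$ has $\int|\mathrm{II}|^2\ge c$, so the number of components is bounded. Gauss-Bonnet on $\Sigma'$ bounds their genera.

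\textsl{Step 2: admissibility.} Put $u'=x'/|x'|$, and truncate $m'$ to $[\ep,\ep^{3/4}]$, which changes it by a bounded factor. On the part of $\Sigma'$ over a good $B_i(2)$ we have $\nu+|\nabla m'|\ls s_i+r_i$ by (\ref{eq:defect}). For the indices that occur, $\sum r_i^2\ls1$ and $\sum r_i^3\ls\ep$, by lemma \ref{lem:planes} (ii) and (\ref{eq:geom}). Each cap contributes $O(1)$ and $O(\ep^{9/4})$ to the two integrals in (\ref{eq:adm}). With (\ref{eq:sums}), the new triple is admissible.

\textsl{Step 3: the value of $\cA$.} Pull $\omega$ back to a neighbourhood of $S^5\times[0,1]$ in $\R^7$ by $(x,m)\mapsto x/|x|$, and cut it off. Consider the affine homotopy from $F$ to $\Phi\circ F$. On $S_i(1)$ its velocity is $O(r_i)$, and by (\ref{eq:Phi}) it sends $\vec S$ to $P_i+O(|\vec S-P_i|+s_i)$. There $d\omega(\cdot,P_i)=O(r_i)$, by (\ref{eq:defect}). So $\int\omega$ changes by at most
\[C\sum r_i\int_{S_i(1)}\big(|\vec S-P_i|+s_i+r_i\big)\ls\ep^{3/2}.\]

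It remains to estimate the integral cycle $Y=(\Phi\circ F)_*S-F'_*\Sigma$. Call $i$ \textit{clean} if $B_i(5)$ meets no cap and no bad ball $B_j(70)$. All but boundedly many indices are clean. For clean $i$, each term of $Y$ differs in $B_i(4)$ from $\sum_{p\in Z_i}[\bar p]$ by the boundary of an integral current of mass $\ls s_ir_i^3$. This follows from lemma \ref{lem:planes} (i), from $(*)$, and from the affine homotopy between $\Phi$ and $\Phi_i$. Hence $Y=\p R'_i$ in $B_i(4)$ with $\mathbf M(R_i')\ls s_ir_i^3$.

By averaging, choose $k_i\in(2,3)$ so that the slices of all the $R'_j$ by all the spheres $\p B_i(k_i)$ have total mass $\ls\sum s_jr_j^2$. Put $U_i=B_i(k_i)\setminus\bigcup_{j<i}B_j(k_j)$, and let $R$ be the sum over clean $i$ of the restrictions of $R'_i$ to $U_i$. The integral cycle $Y-\p R$ consists of pieces of these slices and of a part of mass $\ls\ep^{3/2}$ near the bad balls and the caps. By (\ref{eq:sums}), $\mathbf M(R)\ls\ep^{3/2}$ and $\mathbf M(Y-\p R)\ls\ep^{3/4}$. The isoperimetric inequality now gives
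\[|Y(\omega)|\ls\mathbf M(R)+\mathbf M(Y-\p R)^{3/2}\ls\ep^{9/8}.\qedhere\]
\end{proof}

\section{End of the proof of theorem \ref{thm:loj}: \newline surfaces of bounded genus}\label{sec:bounded}

\begin{Prop}\label{prop:bounded}
Let $(\Sigma_k,u_k,m_k)$ be $(\Lambda,\ep_k)$-admissible, with $\ep_k\to0$, $\cA(u_k)\to A$, and with bounded genus and number of components. Then for some $n$, along a subsequence, $\Psi_n(|\cA(u_k)-A|)\ls\ep_k$.
\end{Prop}

This implies theorem \ref{thm:loj}. If the theorem failed, there would be triples with $\Psi_k(\sigma_k)>\ep_k$, where $\sigma_k=|\cA(u_k)-A|$ and $\ep_k$ tend to $0$ so fast that $\Psi_k(\sigma_k)\le\Psi_j(\sigma_k)$ for all $j\le k$. Propositions \ref{prop:genus} and \ref{prop:bounded} give $\Psi_n(\sigma_k)\ls\ep_k$ along a subsequence. Then $\Psi_{n+1}(\sigma_k)=o(\ep_k)$, a contradiction.

In the proof of proposition \ref{prop:bounded} we pass to subsequences freely and often drop the index $k$. Note that $\cD(u)\ls\ep^{3/2}$.

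\medskip

\textbf{The nodal limit}. The next lemma is the usual bubbling analysis, as in \cite{BC}.

\begin{lem}\label{lem:bubble}
After adding boundedly many marked points, $\Sigma_k$ converges in the sense of Deligne-Mumford to a nodal surface. Away from the nodes $u_k\to u_\infty$ strongly in $W^{1,2}_{loc}$. The map $u_\infty$ is smooth and harmonic on the normalization, and $E(u_\infty)=A$.
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:bubble}]
Suppose that $u_k\rightharpoonup u_\infty$ on a disc where the energy is at most $\sigma_0$. Shrink the disc so that $w_k=u_k-u_\infty\to0$ uniformly on its boundary, with bounded $W^{1,2}$ norm there. Integration by parts gives $\cA(u_k)=\cA(u_\infty)+\cA(w_k)+o(1)$, and $E$ splits in the same way. So $\cD(u_\infty)+E(w_k)=\cA(w_k)+o(1)\le CE(w_k)^{3/2}+o(1)$. For small $\sigma_0$ the convergence is therefore strong and $u_\infty$ has no defect. By (\ref{eq:force}) it is weakly harmonic, hence smooth \cite{He}, also across punctures. By (\ref{eq:iso}), a non-constant limit on a closed surface has energy at least $\sigma_0$.

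Next consider a cylinder $[0,\ell]\times S^1$ whose unit subcylinders all have very small energy. Its total energy is at most $\sigma_0$, since otherwise a subcylinder with short boundary would violate (\ref{eq:iso}). The energy $e(s)$ of $[s,\ell-s]\times S^1$ then satisfies $e\le C(\ep^{3/2}-e')$, so
\begin{equation}\label{eq:neckdecay}
e(s)\ls e^{-cs}+\ep^{3/2}.
\end{equation}

Choose the subsequence and the marked points so that the limit has as many non-constant components as possible. Suppose that energy concentrates at a smooth point, or that a definite amount remains on unit cylinders tending to a node. Rescaling if necessary at the smallest discs of energy $\sigma_0$, we find discs that shrink to a point of the limit and on which $u_k$ has a non-constant limit. Marking three points in them creates one more non-constant component, a contradiction. So the convergence is strong, and by (\ref{eq:neckdecay}) no energy is lost at the nodes.
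\end{proof}

Remove small discs about the nodal points from the normalization, and call the result $\Sigma^0$. In plumbing coordinates \cite{HK}, $\Sigma_k$ is obtained from $(\Sigma^0,g_b)$ by attaching necks $N_{t_e}$, $t_e=e^{-\ell_e+i\vartheta_e}$, with $b\to0$ and $t_e\to0$. Here $g_b$ is a finite dimensional analytic family of metrics. We take them with a common area form, and fixed and cylindrical near $\p\Sigma^0$. The necks carry the cylindrical metric.

A component of $\Sigma^0$ on which $u_\infty$ is constant is a \textit{ghost}. Let $\Sigma^*$ be the union of the other components, and let $d$ be the distance from $\Sigma^*$ in $\Sigma_k$. A component of $\Sigma_k$ that does not meet $\Sigma^*$ has energy $\ls\ep^{3/2}$ by (\ref{eq:iso}), and we discard it. The weight $m$ is used only to obtain
\begin{equation}\label{eq:weight}
\int\nu\,e^{-\gamma d}\le C_\gamma\,\ep\qquad\text{for every }\gamma>0 .
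\end{equation}
To see this, note that $\log(m/\ep)$ has bounded Dirichlet energy. By (\ref{eq:adm}) and strong convergence it is bounded on a set of definite measure in each component of $\Sigma^*$. So its mean on a unit ball at distance $d$ is $\ls1+\sqrt d$. By Trudinger's inequality the integral of $(m/\ep)^2$ on that ball is $\ls e^{C\sqrt d}$. Hence $\int m^2e^{-2\gamma d}\le C_\gamma\ep^2$, and (\ref{eq:weight}) follows by Cauchy-Schwarz.

We now cut every neck with $\ell_e\ge|\log\ep|^2$ near its middle. By (\ref{eq:neckdecay}) both sides can be capped by discs of energy $\ls\ep^{3/2}$. Each half neck with its cap is conformally a disc, which we add to $\Sigma^0$ with a fixed metric. The conformal factor is $\ls e^{-s}$ at distance $s$ along the half neck, so (\ref{eq:weight}) persists. We discard again the components that do not meet $\Sigma^*$. The energy has changed by $O(\ep^{3/2})$, and still $\cD(u)\ls\ep^{3/2}$.

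The remaining necks have $\ell_e\le|\log\ep|^2$. Summing the square root of (\ref{eq:neckdecay}) along them shows that $u_\infty$ takes the same value at the two sides of each remaining node.

\medskip

\textbf{Reduction to finite dimensions}. Fix a small absolute constant $\sigma$. Enlarge $\Sigma^0$ so that lemma \ref{lem:neck} applies to the boundary values of $u_\infty$ at each node, and so that $u_\infty$ oscillates by less than $\sigma$ on the removed discs. Take finitely many smooth functions $\chi_j$, compactly supported in the interior of $\Sigma^0$, and set
\[\|W\|^2=\int|\nabla W|^2+\sum_j\Big|\int\chi_jW\Big|^2 .\]
On each ghost we take a single $\chi_j\ge0$, not identically zero. On $\Sigma^*$ we take enough of them to ensure, by Rellich's theorem, that
\[\int_{\Sigma^*}(1+|\nabla u_\infty|^2)|W|^2+\int_{\p\Sigma^*}(1+|\nabla u_\infty|)|W|^2\le\sigma\|W\|^2 .\]
On a unit ball at distance $d$ we then have $\int|W|^2\ls(1+d)\|W\|^2$.

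For $y=(c,b,t)$, with $c_j\in\R^6$, consider on the surface with parameters $(b,t)$ the functional
\[\cE_y(v)=E(v)+\frac12\sum_j|h_j|^2,\qquad h_j=\int\chi_jv-c_j .\]
Its critical points among maps to $S^5$ solve
\begin{equation}\label{eq:EL}
-\Delta v+\sum\chi_jh_j=\lambda v,\qquad\lambda=|\nabla v|^2+\sum\chi_j\la h_j,v\ra .
\end{equation}
On a neck, with coordinates $(s,\phi)$, the \textit{flux} $a_e=\oint v\wedge\p_sv\,d\phi$ is independent of $s$. Put $y_\infty=(\int\chi_ju_\infty,0,0)$.

\begin{lem}\label{lem:family}
For $y$ near $y_\infty$ there are critical points $v_y$ of $\cE_y$ such that $f(y)=\cE_y(v_y)$ and the fluxes $a_e(y)$ are real analytic functions of $(c,b,\mathbf t(t_e))$, with $f(y_\infty)=A$. Moreover
\begin{equation}\label{eq:hardy}
\int(|\nabla v_y|^2+|\lambda|)|W|^2\le C_1\sigma\|W\|^2
\end{equation}
for all $W$, with $C_1$ an absolute constant.
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:family}]
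First let $v$ be any solution of (\ref{eq:EL}) with $y$ close to $y_\infty$, which is $C^1$-close to $u_\infty$ on $\Sigma^0$ and is given by lemma \ref{lem:neck} on the necks. The $h_j$ are then as small as we wish. On each component of the complement of $\Sigma^*$ we have $|v-p|\le\sigma$ for a constant $p$. Multiply (\ref{eq:EL}) by $(v-p)|W|^2$ and integrate over that component. This bounds $\int|\nabla v|^2|W|^2$ there by $C\sigma\int|\nabla W|^2$, a boundary term on $\p\Sigma^*$, and a term $O(|h|\|W\|^2)$. By the choice of the $\chi_j$, (\ref{eq:hardy}) follows. So the Hessian $\|W\|^2-\int\lambda|W|^2$ of $\cE_y$ is at least $\frac12\|W\|^2$. This applies also to $u_\infty$ on the normalization.

Now look for $v\in H^3(\Sigma^0,S^5)$ solving (\ref{eq:EL}), whose normal derivatives match those given by $\mathcal N(v|_{\p\Sigma^0},\mathbf t_e)$. Project both equations onto $u_\infty^\perp$ and regard the $\mathbf t_e\in\R^5$ as free variables. This is a real analytic equation with values in $H^1(\Sigma^0)\times H^{3/2}(\p\Sigma^0)$. Harmonic discs in a small ball are determined by their boundary values \cite{JK}, so $u_\infty$ solves it at $y_\infty$.

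Extend a solution of the linearized equation into the removed discs as a Jacobi field. The linearized equation becomes the equation for the Hessian at $u_\infty$ on the closed normalization, with a source on $\Sigma^0$ and a prescribed jump of the normal derivative on $\p\Sigma^0$. It has a unique solution by Lax-Milgram, and this solution is $H^3$ on each side by elliptic regularity. The analytic implicit function theorem and lemma \ref{lem:neck} give the result.
\end{proof}

From now on $y=y_k$ consists of $c_j=\int\chi_ju_k$ and the moduli of $\Sigma_k$. Thus $y_k\to y_\infty$. Write $v=v_y$ and $w=u-v$. The symbol $\nu$ still denotes the defect of $u$.

\begin{lem}\label{lem:close}
$|E(u)-f(y)|+\|w\|^2+\cD(v)\ls\ep^{3/2}$. In particular $|h_j|\ls\ep^{3/4}$.
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:close}]
Since $\la v,w\ra=-|w|^2/2$, equation (\ref{eq:EL}) gives
\[E(u)-f(y)=\cE_y(u)-\cE_y(v)=\frac12\|w\|^2-\frac12\int\lambda|w|^2 .\]
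By (\ref{eq:hardy}) this lies between $\frac14\|w\|^2$ and $\|w\|^2$. In particular $\|w\|\to0$. It is also at most $\cD(u)-\cD(v)+\cA(u)-\cA(v)$. The functional $\cA$ is a cubic form on $\R^6$-valued maps, and Stokes' theorem gives
\[\cA(u)-\cA(v)=3\int\re\Omega(w,v_1,v_2)+O\Big(\int|\nabla v||w||\nabla w|\Big)+\cA(w).\]
By the isoperimetric inequality $|\cA(w)|\ls\|w\|^3$. By (\ref{eq:defect}) and (\ref{eq:hardy}), the other terms are at most $\sqrt\sigma\,(\cD(v)+\|w\|^2)$ times an absolute constant. Absorbing them gives $\|w\|^2+\cD(v)\ls\cD(u)$.
\end{proof}

\textbf{The gradient of the reduced energy}. Lemma \ref{lem:close} alone would only give a gradient of size about $\ep^{3/4}$. To reach $\ep$ we use (\ref{eq:weight}), which requires decay away from $\Sigma^*$. Let $\xi$ be a tangent vector at $y$, denote by a dot the derivative along $\xi$, and normalize
\[|\xi|_y:=|\dot c|+|\dot b|+\sum_e\big(|\dot\vartheta_e|+\ell_e^{-2}|\dot\ell_e|\big)=1 .\]
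We realize $\dot\ell_e$ and $\dot\vartheta_e$ by a variation $\dot g$ of the metric, of size $\ls\ell_e^2$, supported on the middle unit cylinder of the neck. Let $d_e$ be the maximum of $d$ on the neck $e$. Recall that $d\ls|\log\ep|^2$.

\begin{lem}\label{lem:decay}
For some $c>0$ we have $|\nabla v|\ls e^{-cd}+\ep^{3/4}$, $|\nabla\dot v|\ls1$, $|\dot v|\ls(1+d)^{1/2}$, and
\[|\nabla\dot v|\ls e^{-cd}+\ep^{2/3}+\sum_e|\dot a_e|\min\{1,e^{c(d_e-d)}\}.\]
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:decay}]
There is $R$ such that for large $k$, for each ball $B=B_R(z)$ disjoint from $\Sigma^*$, each function $Y$ and each constant $\alpha$,
\begin{equation}\label{eq:liouville}
|\nabla Y(z)|\le\frac14\sup_B|\nabla Y|+R\sup_B|\Delta Y-\alpha\chi|+R\max\Big|\oint\p_sY\,d\phi\Big| .
\end{equation}
Here $\chi$ is the function $\chi_j$ of the ghost meeting $B$, if there is one, and the maximum is over the neck circles in $B$. Otherwise, letting $R\to\infty$, we would obtain a non-constant function with bounded gradient, zero fluxes and $\Delta Y=\alpha\chi$, on a cylinder or on a ghost with cylindrical ends. The divergence theorem gives $\alpha=0$. Then $Y$ is bounded and harmonic, hence constant.

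Let $M(\varrho)=\sup_{d\ge\varrho}|\nabla v|$. It is small for large $\varrho$ and $k$, by lemmas \ref{lem:bubble} and \ref{lem:close} and small energy regularity. By (\ref{eq:defect}), $\p_sv+J_v\p_\phi v$ is bounded by a multiple of the defect of $v$. Also $\oint J_v\p_\phi v=O(\sup|\nabla v|^2)$. Choosing a good circle in each unit cylinder and using $|\Delta v|\le|\nabla v|^2$, we find $|\oint\p_sv|\ls\ep^{3/4}+M^2$ on the necks. So (\ref{eq:liouville}) gives, with $R'=R+10$,
\[M(\varrho+R')\le\tfrac14M(\varrho)+CM(\varrho)^2+C\ep^{3/4}.\]
Iterating proves the bound on $\nabla v$. By elliptic estimates it holds for $\nabla^2v$ too.

In the middle of a neck $d\ge\ell_e/2-1$. So, after decreasing $c$, all terms containing $\dot g$ in the derivative of (\ref{eq:EL}) are $\ls e^{-cd}+\ep^{2/3}$. The positivity of the Hessian gives $\|\dot v\|\ls1$, and hence $|\dot h_j|\ls1$. Local elliptic estimates give $|\dot v|\ls(1+d)^{1/2}$ and $|\nabla\dot v|\ls1$. Outside $\Sigma^*$ the differentiated equation now reads
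\[|\Delta\dot v-\alpha\chi|\ls|\nabla v||\nabla\dot v|+e^{-cd}+\ep^{2/3},\]
where $\alpha$ is the value of $\dot h_j-\la\dot h_j,v\ra v$ at one point of the ghost. Differentiating the definition of $a_e$ and the identity $\la v,\p_sv\ra=0$, we get on the neck $e$
\[\Big|\oint\p_s\dot v\,d\phi\Big|\ls|\dot a_e|+\sup|\nabla v|\,\sup(|\dot v|+|\nabla\dot v|+|\dot g|)\ls|\dot a_e|+e^{-cd}+\ep^{2/3},\]
with the suprema taken on the circle. Thus for large $\varrho$ the function $\dot M(\varrho)=\sup_{d\ge\varrho}|\nabla\dot v|$ satisfies
\[\dot M(\varrho+R')\le\tfrac12\dot M(\varrho)+C\Big(e^{-c\varrho}+\ep^{2/3}+\sum_{d_e\ge\varrho}|\dot a_e|\Big),\]
and a second iteration ends the proof.
\end{proof}

\begin{lem}\label{lem:grad}
For every tangent vector $\xi$ at $y=y_k$, with the convention $0/0=0$,
\begin{equation}\label{eq:grad}
|df(\xi)|\le C\ep\Big(|\xi|_y+\sum_e\frac{|da_e(\xi)|}{|a_e|^{1/2}}\Big).
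\end{equation}
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:grad}]
Let $|\xi|_y=1$, and let $K=\dot v\otimes v-v\otimes\dot v$, so that $K$ is skew and $Kv=\dot v$. For $\R^6$-valued maps $z$ put
\[G(z)=\frac d{ds}\Big|_{s=0}\cE_{y+s\xi}(e^{sK}z).\]
This is a quadratic polynomial in $z$, with coefficients bounded by a power of $|\log\ep|$. The functional $z\mapsto\cE_{y+s\xi}(e^{sK}z)$ on maps to $S^5$ has the critical point $e^{-sK}v_{y+s\xi}=v+O(s^2)$. Hence $G(v)=df(\xi)$, and $DG(v)$ vanishes on fields tangent to $S^5$ along $v$. The normal part of $w$ is $-\frac12|w|^2v$. So lemma \ref{lem:close} gives
\[|G(u)-df(\xi)|\ls|\log\ep|^C\int(|w|^2+|\nabla w|^2)\ls\ep .\]
The penalty term has zero derivative at $u$, so (\ref{eq:force}) applies to $G(u)$ with $W=Ku$. Using $|\nabla u|\le|\nabla v|+|\nabla w|$, lemma \ref{lem:decay}, (\ref{eq:weight}) and $\int\nu\ls\ep^{2/3}$, we obtain
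\[|G(u)|\ls\ep+\sum_e|\dot a_e|\,I_e,\qquad I_e=\int\nu\min\{1,e^{c(d_e-d)}\}.\]
By (\ref{eq:weight}) with $\gamma=c/2$ we have $I_e\ls\min\{\ep e^{cd_e/2},\ep^{2/3}\}$. Computing the flux where $d$ is largest gives $|a_e|\ls e^{-cd_e}+\ep^{3/4}$. Therefore $I_e|a_e|^{1/2}\ls\ep+\ep^{2/3+3/8}\ls\ep$.
\end{proof}

\textbf{The o-minimal argument}. We use the following facts about the structure $\R_{an,\exp}$, see \cite{DM1} and \cite{DM2}. It contains the exponential and all analytic functions restricted to compact boxes, and it has definable choice. A definable function of one variable is $C^1$ and monotone near $0^+$. Every definable function is bounded at infinity by an iterate of $\exp$.

Consequently, if $\varphi>0$ is definable and $\varphi(0^+)=0$, then $\varphi=o(1/\log_n\frac1\sigma)$ for some $n$. The definable function $\varphi'\Psi_n$ has a limit at $0^+$, which is zero by l'H\^opital's rule. So $\varphi'\le1/\Psi_n$ near $0$.

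\begin{proof}[\bf proof of proposition \ref{prop:bounded}]
Use the bounded coordinates $(c,b,\vartheta_e,1/\ell_e)$, with $|\vartheta_e|<2\pi$ and all $\ell_e$ finite. By lemma \ref{lem:family}, the functions $f$ and $a_e$ are definable. So is the set $\mathcal Y$ of pairs $(y,\ep)$, $\ep>0$, for which (\ref{eq:grad}) holds for all $\xi$. Put
\[\gamma(\sigma)=\inf\{\ep:\ (y,\ep)\in\mathcal Y,\ |f(y)-A|=\sigma\}.\]
We may assume that $f(y_k)\ne A$ for all $k$, since otherwise lemma \ref{lem:close} concludes. Then $\gamma$ is finite near $0^+$. Choose a definable curve $(y(\sigma),\ep(\sigma))$ in $\mathcal Y$ with $|f(y(\sigma))-A|=\sigma$ and $\ep(\sigma)\le\gamma(\sigma)+\sigma$.

Near $0^+$ the coordinates of $y(\sigma)$ are bounded and monotone, and so are the square roots of the absolute values of the components of each $a_e$. So the bracket in (\ref{eq:grad}), for $\xi=y'(\sigma)$, is at most $\varphi'(\sigma)$ for a definable $\varphi>0$ with $\varphi(0^+)=0$. Hence $1\le C(\gamma(\sigma)+\sigma)/\Psi_n(\sigma)$, which gives $\Psi_n\ls\gamma$ near $0$. By lemma \ref{lem:grad}, $\Psi_n(|f(y_k)-A|)\ls\ep_k$. Finally $f(y_k)$ differs from the original $\cA(u_k)$ by $O(\ep_k^{3/2})$.
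\end{proof}

\section{Proof of theorems \ref{thm:main} and \ref{thm:ancient}: slicing the flow}\label{sec:flow}

\textbf{The rescaled flow}. Let $q$ be a smooth function on $X$, equal to $\dist(\cdot,x_0)^2$ near $x_0$ and positive elsewhere. Put $\kappa=T-t=e^{-\tau}$, and let $M=M_\tau$ be $L_t$ in the metric $g/\kappa$. In this metric set
\[Q=q/\kappa,\qquad x=\tfrac12\nabla Q,\qquad\rho=(4\pi)^{-3/2}e^{-Q/4},\qquad V=H+\tfrac12x^\perp,\qquad\cF=\int_M\rho .\]
Then $|\nabla x-\mathrm{Id}|\ls\kappa Q$, $\big||x|^2-Q\big|\ls\kappa Q^2$ and $|x|^2\ls Q$. In $\C^3$ we take $Q=|x|^2$, and these errors are absent. For ancient solutions we take $T=0$ and read $\kappa=0$ in all estimates below.

The maximum principle and the monotonicity formula \cite{Hu} give $|\theta|\ls1$ and $\vol\{Q\le R^2\}\ls R^3$ for $R\ge1$. For ancient solutions these bounds are assumed. Let $\ep>0$ be any number with
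\[\ep\ge\|V\|+\sqrt\kappa,\qquad\|V\|^2=\int_M|V|^2\rho .\]
When $M$ is not compact, the finiteness of $\|V\|$ justifies the integrations by parts. Put $\mathbf e=|H|^2+|x^\perp|^2$.

\begin{lem}\label{lem:flux}
For every interval $I$, and without smallness of $\ep$, we have $\int_{\{\theta\in I\}}\mathbf e\,\rho\ls\ep(|I|+\ep)$.
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:flux}]
Let $Y=(Jx)^\top$. Then $x^\perp=-JY$ and $V=J\xi$, where $\xi=\nabla\theta-Y/2$. Moreover $\dv_MY=\la x,\nabla\theta\ra+O(\kappa Q)$, so
\[\dv_M(\rho Y)=\big(\la x,\xi\ra+O(\kappa Q)\big)\rho .\]
Multiply by $g(\theta)$, where $g'=\mathbf 1_I$ and $|g|\le|I|$, and integrate. We obtain $|\int_{\{\theta\in I\}}\la\nabla\theta,Y\ra\rho|\ls|I|\ep$. Now substitute $Y=2\nabla\theta-2\xi$.
\end{proof}

\textbf{Concentration of the angle}. From now on $\ep$ is small, so $\int\mathbf e\rho\ls\ep$.

\begin{lem}\label{lem:conc}
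There is a set $\mathcal C\subset\R$ of bounded cardinality such that $h=\dist(\theta,\mathcal C)$ satisfies, for $\ep\le k\ls1$ and $R\ge1$,
\[\int_{\{h\le k\}}\mathbf e\rho\ls k\ep,\qquad\int_{\{h\ge k\}}\rho^3\ls\Big(\frac\ep k\Big)^3,\qquad\int_{\{Q\le R^2\}}\mathbf e\ls e^{R^2}\ep^{3/2}.\]
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:conc}]
For a small $\sigma>0$ choose $\mathcal C$ so that $\int_{\{\theta\in I\}}\rho\le\sigma$ for each component $I$ of $\R\setminus\mathcal C$. The first bound is lemma \ref{lem:flux}. Fix $I$ and put $g=\mathbf 1_{\{\theta\in I\}}\min\{h,k\}$ and $B=\int g^2\rho$. By lemma \ref{lem:flux}, $\int(|\nabla g|^2+\mathbf eg^2)\rho\ls k\ep$. The first variation formula for the field $g^2\rho x$ gives $\int Qg^2\rho\ls B+k\ep$.

The inequality of Michael and Simon \cite{MS}, after an isometric embedding of $X$, reads $\|G\|_{L^6}^2\ls\int|\nabla G|^2+(1+|H|^2)G^2$. For $G=g\sqrt\rho$ it gives $\|G\|^2_{L^6}\ls B+k\ep$. Splitting $B$ at $Q=R_0^2$ and using H\"older's inequality,
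\[B\ls\big(R_0^{-2}+(\sigma e^{R_0^2/4})^{2/3}\big)(B+k\ep).\]
Choose $R_0$ large and then $\sigma$ small. We get $B\ls k\ep$ and $\|G\|_{L^6}^2\ls k\ep$, which implies the second bound. For the third, take $k=\sqrt\ep$ and use $\mathbf e\ls|V|^2+R^2$ on $\{h\ge k\}$.
\end{proof}

\textbf{An admissible slice}.

\begin{lem}\label{lem:slice}
There is a $(C,\ep)$-admissible triple $(S,u,m)$ with
\[\Big|\cF-\frac{\cA(u)}{4\pi}\Big|\ls\frac{\ep}{|\log\ep|^2}.\]
\end{lem}

\begin{proof}[\bf proof of lemma \ref{lem:slice}]
Put $m=\min\{\ep+h,\ep^{3/4}\}$, so that $|\nabla m|^2\le\mathbf e$. Sum the first two bounds of lemma \ref{lem:conc} over dyadic $k$, and use the third where $m=\ep^{3/4}$. This shows that on $\{Q\le4\}$
\[\int\frac{\mathbf e}{m^2}\ls1,\qquad\int m\ls\ep,\qquad\int\mathbf e\ls\ep^{3/2}.\]
By the coarea formula the same bounds hold on a regular level $S=\{Q=r^2\}$ with $1<r<2$. Give $S$ the boundary orientation and $r^{-2}$ times the induced metric. In rescaled normal coordinates $x$ is the position vector, and the Calabi-Yau structure is flat up to $O(\kappa)$. Define
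\[u=e^{-i\theta/3}\,x/r:S\to S^5 .\]
On $S$ the form $\la ix,dx\ra$ is $O(|x^\perp|+\kappa)$, so $\frac12|\nabla u|^2=1+O(\mathbf e+\kappa)$. The terms of $du$ containing $d\theta$ are complex multiples of $u$, so they do not contribute to $u^*\omega$. Let $(n,e_1,e_2)$ be an oriented orthonormal frame of $M$ with $n=x^\top/|x^\top|$. Then $\Omega(x,e_1,e_2)=(|x^\top|-i\la Y,n\ra)e^{i\theta}$, and therefore
\[*u^*\omega=|x^\top|/r+O(\kappa)=1+O(\mathbf e+\kappa).\]
So $\nu^2\ls\mathbf e+\ep^2$ and the triple is admissible. By the divergence theorem,
\begin{equation}\label{eq:vol}
\cA(u)=r^{-3}\int_{\{Q<r^2\}}\dv_Mx^\top+O(\kappa)=3r^{-3}\vol\{Q<r^2\}+O(\ep^{3/2}).
\end{equation}

To compare this with $\cF$, put
\[p(s)=(4\pi)^{-3/2}e^{-s^2/4}-\frac3{4\pi r^3}\mathbf 1_{\{s<r\}},\qquad\zeta(s^2)=s^{-3}\int_0^s\varsigma^2p(\varsigma)\,d\varsigma .\]
The function $\zeta(Q)$ is Lipschitz and $3\zeta+2Q\zeta'=p(\sqrt Q)$. Since $\int_0^\infty s^2p=0$, for large $Q$ we have $\zeta=-2\rho/Q+O(\rho/Q^2)$ and $2\zeta'=\rho/Q+O(\rho/Q^2)$. The leading terms cancel in $2\zeta'+\zeta/2$, which is thus $O(\rho/(1+Q)^2)$. The first variation formula for $\zeta x$ gives
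\[\int_Mp(\sqrt Q)=\int_M\Big(2\zeta'+\frac\zeta2\Big)|x^\perp|^2-\int_M\zeta\la V,x^\perp\ra+O(\kappa),\]
whose absolute value is $\ls\ep^2+\int\mathbf e\rho\,(1+Q)^{-2}$. Split the last integral at $Q=\frac14|\log\ep|$. The inner part is $\ls\ep^{5/4}$ by lemma \ref{lem:conc}, and the outer part is $\ls\ep|\log\ep|^{-2}$ by lemma \ref{lem:flux}. Together with (\ref{eq:vol}) this proves the lemma.
\end{proof}

Since $\Psi_n(C\ep|\log\ep|^{-2})\ls\ep$, theorem \ref{thm:loj} and lemma \ref{lem:slice} give a \L ojasiewicz inequality for the Gaussian area. For every $\Theta$ there is $n$ such that, whenever $|\cF-\Theta|$ is small enough,
\begin{equation}\label{eq:gauss}
\Psi_n(|\cF-\Theta|)\ls\|V\|+\sqrt\kappa .
\end{equation}
If the right side is not small, this holds trivially.

\begin{proof}[\bf proof of theorem \ref{thm:main}]
Let $\varphi$ be either the constant $1$ or a compactly supported $C^1$ function of the rescaled normal coordinates. Let $\alpha$ be a compactly supported smooth $3$-form in these coordinates. Huisken's computation \cite{Hu} and the homotopy formula give
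\begin{equation}\label{eq:evol}
\frac d{d\tau}\int\varphi\rho=\int\big(\la\nabla\varphi,V\ra-\varphi|V|^2\big)\rho+O(\kappa),\qquad\frac d{d\tau}\int\alpha=\int\iota_Vd\alpha .
\end{equation}
So $\cF$ has a limit $\Theta$ as $\tau\to\infty$. Put $\ep=\|V\|+e^{-\tau/2}$ and $G=\cF-\Theta+C_2e^{-\tau}$. For large $C_2$ we have $-G'\ge\ep^2/2$, and $G$ decreases to $0$. By (\ref{eq:gauss}), $\Psi_n(G)\ls\ep$ for large $\tau$. Hence
\[-\frac d{d\tau}\,\frac1{\log_n(1/G)}=\frac{-G'}{\Psi_n(G)}\ge c\,\ep .\]
So $\int^\infty(\ep+\ep^2)\,d\tau<\infty$. By (\ref{eq:evol}), the measures and the currents $M_\tau$ converge as $\tau\to\infty$.

The limit is identified as in \cite{N1}. Take times at which $\ep\to0$ and the sets $\mathcal C$ of lemma \ref{lem:conc} converge to $\{\theta_1,\dots,\theta_N\}$. Since $\int|\nabla\theta|\rho\to0$, we can cut $M_\tau$ along levels of $\theta$ that separate the $\theta_j$ and whose areas tend locally to zero. Along a subsequence the pieces converge to integral cycles $C_j$. On the $j$-th piece $\theta\to\theta_j$ locally in measure. So $C_j$ is calibrated by $\re(e^{-i\theta_j}\Omega)$ and no mass is lost. Finally $C_j$ is a cone, because $\int|x^\perp|^2\rho\to0$.

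A parabolic rescaling of the flow, at time $s<0$, is $\sqrt{-s}\,M_\tau$ with $\tau\to\infty$. So every tangent flow equals $\sum\|C_j\|$ at all negative times.
\end{proof}

\begin{oss}
Since $-G'\ge cG^2$, we have $G\ls1/\tau$. The integrals in (\ref{eq:evol}) therefore converge at the rate $O(1/\log_n\tau)$. The proof gives no bound on $n$.
\end{oss}

\begin{proof}[\bf proof of corollary \ref{cor:final}]
Rescale the flow parabolically about $(x_0,T)$ by factors tending to infinity. In a ball $B_R$, the flat distance between the slices at times $-1$ and $0$ is at most $\int_{-1}^0\int_{B_R}|H|$. The area ratio bound gives $\int_{-1}^0\int_{B_R}|H|^2\le C_R$, so the times in $[-\delta,0]$ contribute at most $C_R\sqrt\delta$. The contribution of $[-1,-\delta]$ tends to zero, by lemma \ref{lem:flux} and the integrability of $\ep+\ep^2$. So the dilations of $L_T$ converge to $\sum C_j$.
\end{proof}

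\begin{proof}[\bf proof of theorem \ref{thm:ancient}]
Formulas (\ref{eq:evol}) hold without error term, the bound on area ratios allowing $\varphi=1$ (see \cite{E}, chapter 4). So $\cF$ increases to a finite limit $\Theta$ as $\tau\to-\infty$, and $G=\Theta-\cF\ge0$ satisfies $G'=\|V\|^2$. Where $G>0$, (\ref{eq:gauss}) gives $\frac d{d\tau}\big(1/\log_n(1/G)\big)\ge c\|V\|$. On an interval where $G=0$ we have $V=0$. Hence $\int_{-\infty}\|V\|\,d\tau<\infty$, and we conclude as for theorem \ref{thm:main}.
\end{proof}

\end{document}
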